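\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\tw}{tw}
\newcommand{\defn}[1]{\emph{#1}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{\bf Almost-Linear Bounds in the\\ Planar and Apex Minor Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Robertson and Seymour proved that the graphs excluding a planar graph $H$ as a minor have bounded treewidth. Eppstein proved the same for the graphs of radius $r$ excluding an apex graph $A$. We determine the exponents in both theorems. If $H$ and $A$ have $t$ vertices, then the treewidth is at most $t^{1+o(1)}$ in the first case, and at most $(rt)^{1+o(1)}$ in the second. Both bounds are tight up to the $o(1)$ term. The best previous exponent for planar graphs was $6$, and no argument that first finds a square grid minor can go below $2$. Our proof shows that a graph of large treewidth either has enough crossings to route any planar graph, or contains a thickened copy of another graph, with little loss in the product of thickness and treewidth.
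\end{abstract}

\section{Introduction}

Much of graph minor theory rests on knowing which minors are forced by large treewidth\footnote{Graphs are finite, and $\tw(G)$ is the treewidth of $G$. An \defn{$H$-model} in $G$ consists of disjoint connected \defn{branch sets}, one for each vertex of $H$, with an edge of $G$ between the branch sets of any two adjacent vertices. So $H$ is a minor of $G$ exactly when $G$ has an $H$-model. A graph is \defn{subcubic} if it has maximum degree at most $3$. A \defn{flow} assigns non-negative weights to paths, and its \defn{congestion} is the largest total weight through an edge. The notation $O^\ast$ hides poly-logarithmic factors.}. The qualitative answer is the `Planar Minor Theorem' of Robertson and Seymour.

\begin{thm}[\cite{RS86}]
For each planar graph $H$, the treewidth of $H$-minor-free graphs has a finite maximum $g(H)$.
\end{thm}

Say $H$ has $t$ vertices. Complete graphs show that $g(H)\geq t-2$, and $g(H)\in\Omega(t\log t)$ when $H$ is a square grid~\cite{RST94}. All previous general upper bounds go through grids. Namely, $H$ is a minor of the $2t\times 2t$ grid~\cite{RST94}, and treewidth $O^\ast(t^c)$ forces this grid. Chekuri and Chuzhoy~\cite{CC16} were the first to obtain a constant $c$. Chuzhoy and Tan~\cite{CT21} reached $c=9$, and Hajiaghayi~\cite{Haj26} recently reached $c=6$.

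This route cannot give $g(H)\in o(t^2)$, since $t/3$ nested triangles need a grid of side $\Omega(t)$, and forcing such a grid takes treewidth $\Omega(t^2)$. Linear or nearly linear bounds are known for special graphs $H$, including forests, apex-forests, wheels, and planar graphs with components of bounded size; see \cite{LS15,GHOR24} and the references there.

A graph $A$ is \defn{apex} if deleting some vertex makes it planar. For such graphs, Eppstein proved the `Apex Minor Theorem'.

\begin{thm}[\cite{Epp00}]
For each apex graph $A$ and integer $r$, the treewidth of $A$-minor-free graphs of radius at most $r$ has a finite maximum $g(A,r)$.
\end{thm}

Hendrey and Wood~\cite{HW25} gave the first bound polynomial in both $r$ and $t=|V(A)|$. They excluded a grid of side $16rt^2$, and deduced that $g(A,r)\in O^\ast(r^9t^{18})$. With \cite{Haj26} this becomes $O^\ast(r^6t^{12})$. With a theorem of Gorsky, Stamoulis, Thilikos and Wiederrecht~\cite{GSTW25}, it gives a bound that is linear in $r$ and polynomial, of very large degree, in $t$.

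This paper determines the exponent in both theorems. For $x\geq3$ let
$$\psi(x):=\exp\big(\sqrt{\log x\,\log\log x}\big),$$
so that $\psi(x)^{O(1)}=x^{o(1)}$.

\begin{thm}\label{Planar}
Every planar graph $H$ with $t\geq3$ vertices satisfies $g(H)\leq t\,\psi(t)^{O(1)}$.
\end{thm}

\begin{thm}\label{Apex}
Every apex graph $A$ with $t\geq3$ vertices satisfies $g(A,r)\leq rt\,\psi(rt)^{O(1)}$ for all $r\geq1$.
\end{thm}

Theorem~\ref{Planar} is tight up to the factor $\psi(t)^{O(1)}$ for every $H$. In other words, large treewidth forces planar minors almost as efficiently as a complete graph of the same treewidth does. Section~\ref{Lower} shows that $g(K_{3,t},r)\in\Omega(rt)$, so Theorem~\ref{Apex} is tight in the same sense. Applying Theorem~\ref{Planar} to a grid, and to a disjoint union, gives the following.

\begin{cor}
Treewidth $n^{2+o(1)}$ forces an $n\times n$ grid minor. Treewidth $(ht)^{1+o(1)}$ forces $h$ disjoint models of any given planar graph with $t$ vertices.
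\end{cor}

The proof is a dichotomy. Take a path-of-sets system of poly-logarithmic length. Call a part of it \emph{rich} if many disjoint paths run through it and all touch one connected subgraph that avoids them. If every part is rich, then the system contains every planar graph of nearly its width (Section~\ref{Rich}). If some part is not rich, then most paths there run in flat strips, and we extract a thickened copy of a new graph (Section~\ref{Poor}). We repeat the argument in the new graph. When it stops, we cut $H$ into pieces that fit in the thickened vertices (Section~\ref{Main}).

Several ingredients come from earlier work. Comparing leaves with long paths in the contact graph of a linkage is due to Leaf and Seymour~\cite{LS15} and Chekuri and Chuzhoy~\cite{CC16}. Playing the cut-matching game~\cite{KRV09} along a path-of-sets system comes from \cite{CC15,CT21}, and Lemma~\ref{Tracks} is a relative of the crossbars in \cite{CT21}. We also use the entropy analysis of \cite{KKOV07}, hierarchical routing in the style of R\"acke~\cite{Rac02}, rounding of short flows by the Local Lemma~\cite{LLRS01}, and the balanced decompositions of Bhatt and Leighton~\cite{BL84}. Turning short paths to a centre into an apex vertex follows \cite{HW25}.

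\section{Tools}

Throughout, $k$ is a sufficiently large integer, and
$$\ell:=\log_2k,\qquad M:=\big\lceil 2^{\sqrt{\ell\log_2\ell}}\big\rceil .$$
Implicit constants are absolute, and we ignore harmless rounding. Note that if $j=O(\ell/\log M)$, then $\ell^{O(j)}=M^{O(1)}$ and $2^j\ell^{O(1)}=M^{o(1)}$.

\subsection*{Systems}

A \defn{system} of \defn{width} $w$ and \defn{length} $q$ is a subcubic graph made of disjoint connected \defn{clusters} $C_1,\dots,C_q$, with the following properties.
\begin{itemize}
\item Each cluster has $w$ \defn{left ports} and $w$ other vertices called \defn{right ports}. Any $j$ left ports are joined to any $j$ right ports by $j$ disjoint paths in the cluster.
\item The edges between clusters form, for each $i<q$, a perfect matching from the right ports of $C_i$ to the left ports of $C_{i+1}$.
\end{itemize}
The left ports of the system are those of $C_1$, and its right ports are those of $C_q$. A \defn{section} is a subsystem formed by consecutive clusters; it can itself serve as a cluster. A \defn{linkage} is a set of disjoint paths, called \defn{wires}, from left ports to right ports. All our systems have width at most $k$.

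\begin{thm}[{\cite{CC15,CC16}; see \cite[Theorem~2.3]{CT21}}]\label{CC}
There is a constant $c$ such that every graph of treewidth at least $\kappa\geq2$ has a subcubic subgraph of treewidth at least $\kappa/(c\log^c\kappa)$, and contains a system of width $w$ and length $q$ whenever $w,q\geq2$ and $\kappa>cwq^{48}\log^c\kappa$.
\end{thm}

Here the connecting paths of a path-of-sets system have been absorbed into the clusters. By deleting the first cluster but keeping the edges that leave it, we may assume that the left ports of the system have degree~$1$.

\subsection*{Flows and expansion}

We use two classical results.
\begin{itemize}
\item[(LR)] Suppose there are $n$ terminals, and every edge-cut separating $j$ of them from $j$ others has at least $j/2$ edges. Then any demands totalling $O(1)$ at each terminal can be routed with congestion $O(\log n)$ (Leighton and Rao~\cite{LR99}).
\item[(LC)] Given disjoint vertex-sets $X_1,\dots,X_p$, there is a flow of congestion at most $1$, on paths joining different sets, whose value is half the sum over $i$ of the minimum edge-cut separating $X_i$ from the other sets (Lov\'asz~\cite{Lov76}, Cherkassky~\cite{Che77}).
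\end{itemize}

\begin{lem}\label{Decomp}
Consider an edge-weighted graph whose vertices have positive integer sizes of total $n$, and let $\phi>0$. The vertices can be partitioned into \defn{pieces}, with weight at most $\phi n\log_2n$ between pieces, so that each bipartition of a piece is crossed by weight at least $\phi$ times the size of its smaller side.
\end{lem}

\begin{proof}
Repeatedly split a piece along a violating bipartition, and charge $\phi$ to each unit of size on the smaller side. Each unit is charged at most $\log_2n$ times.
\end{proof}

\begin{lem}\label{Game}
Start with $n\geq2$ isolated vertices. While there is a partition into parts of size at most $s$ that is crossed by fewer than $\beta n/100$ edges, choose one, and add any matching of at least $\beta n$ edges that all cross it. This process stops after $O(\beta^{-1}\log n)$ rounds.
\end{lem}

\begin{proof}
Give each vertex $v$ a probability distribution $p_v$, initially concentrated on $v$. When an edge $uv$ is added, replace $p_u$ and $p_v$ by their average. Consider the partition chosen in some round. Sum, over all $v$, the mass of $p_v$ outside the part containing $v$. Only crossing edges have changed this sum, each by at most $1$. So fewer than $\beta n/10$ vertices have more than $1/10$ of their mass outside their part. Hence at least $0.9\beta n$ new edges join distributions at total variation distance at least $0.8$. By Pinsker's inequality, the total entropy rises by $\Omega(\beta n)$. It never exceeds $n\log_2n$.
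\end{proof}

\subsection*{Thick graphs}

A \defn{ribbon graph} $\Gamma$ is a multigraph in which the edges at each vertex are assigned to distinct sides of an oriented square. Its surface consists of these squares, with an untwisted band for each edge. Obtain $T_\theta(\Gamma)$ by replacing each square by a $\theta\times\theta$ grid, called a \defn{patch}, and each band by $\theta$ non-crossing edges. This is again a ribbon graph, and
$$T_1(\Gamma)=\Gamma,\qquad T_\theta(T_{\theta'}(\Gamma))=T_{\theta\theta'}(\Gamma).$$
Merging two middle rows and two middle columns of each patch shows that $T_{\theta-1}(\Gamma)$ is a minor of $T_\theta(\Gamma)$.

A ribbon graph $F$ is \defn{drawn in $\Gamma$ with load $b$} if it is drawn without crossings in the surface of $\Gamma$, respecting the cyclic order at each vertex, so that vertices lie in squares, edges traverse bands from end to end, and each square or band holds at most $b$ vertices and edge segments. For a plane graph we use the cyclic orders of its embedding.

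\begin{lem}\label{Draw}
There is a constant $c$ such that if $F$ is drawn in $\Gamma$ with load $b$, then $T_{cb}(\Gamma)$ contains a subdivision of $F$ whose paths use the same bands as the drawing. Moreover, $T_\theta(F)$ is a minor of $T_{cb\theta}(\Gamma)$.
\end{lem}

\begin{proof}
The plane graph in each square has an orthogonal drawing, with the same embedding, in a grid of side $O(b)$~\cite{TT89}. After scaling by a constant, the edges at each vertex can be made to leave by their assigned sides. With $O(b)$ surrounding rings, the outgoing edges can be led to any boundary positions in the correct cyclic order. This gives the subdivision. Now apply $T_\theta$, and note that any two sides of a $\theta\times\theta$ grid are joined by $\theta$ disjoint paths.
\end{proof}

The \defn{double} of a ribbon graph is obtained by replacing each vertex of degree $d$ by a $2d$-cycle (an edge if $d=1$), and each edge by two edges running along its band. It is subcubic, and is drawn in the original graph with load $O(1)$. Every path lifts to a left copy and a right copy. If a system is split into sections, then the doubles of the sections, joined by one copy of each connecting edge, are the clusters of a system of the same width. Here one vertex in the double of each port serves as the port.

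\section{Rich Systems}\label{Rich}

A connected graph with left and right ports is \defn{$N$-rich} if it contains a linkage of $N$ wires, and a connected subgraph that avoids the wires and has a neighbour on each of them. A connected subcubic graph with at least one edge is \defn{balanced} if it has a vertex-ordering in which at most $\ell\sqrt m$ edges leave each interval of $m$ vertices. This section proves the following.

\begin{thm}\label{RichThm}
There is a constant $c$ with the following property. Let $S$ be a system of length at least $\ell^c$ in which every cluster is $N$-rich. Let $F$ be a balanced graph with at most $N/M^c$ vertices. Then $S$ contains an $F$-model and a connected subgraph $Z$ disjoint from it, such that every branch set contains a left port of $S$ and has a neighbour in $Z$.
\end{thm}

The first step is to find flows whose paths meet few wires.

\begin{lem}\label{Short}
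Fix a linkage in a cluster, and call the left ends of its wires terminals. Let $d\geq1$ be an integer, and call a path \defn{short} if it meets at most $6d$ wires. In each case below, there is a flow on short paths with congestion $O(\ell^2)$.
\begin{enumerate}
\item[(a)] There are at least $6d$ terminals, and each must send one unit to other terminals, at most $1/d$ to each.
\item[(b)] The terminals are partitioned into two or more parts of size at least $d$, and each part must send $d$ units to other parts.
\end{enumerate}
\end{lem}

\begin{proof}
Any two sets of $j$ terminals can be linked to the same $j$ right ports, so (LR) applies. Give the edges non-negative lengths of total $1$. In (a), let $\delta(x)$ be the least $\delta$ such that short paths of length at most $\delta$ join $x$ to $d$ other terminals. In (b), let $\delta(X)$ be the least length of a short path from $X$ to another part. By linear programming duality, it suffices to bound $\sum_x\delta(x)$, respectively $d\sum_X\delta(X)$, by $O(\ell^2)$.

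We show that for each $\tau>0$, we have $\delta>5\tau$ for only $O(\ell/\tau)$ terminals, respectively $O(\ell/(d\tau))$ parts. Then $\delta=O(\ell)$ everywhere, and integrating $\min\{k,O(\ell/\tau)\}$ over $\tau$ gives the bound. Call a wire \defn{light} if its length is at most $\tau$. Cut the other wires into disjoint \defn{segments} of length at most $\tau$, using at most $2/\tau$ segments in all.

(a) Route uniform demands using (LR). The total length of this flow is $O(\ell)$. So all but $O(\ell/\tau)$ terminals $x$ have at least half of the terminals within distance $\tau$. For such an $x$, grow a shortest-path tree until it meets exactly $3d$ light wires and segments. Its radius is at most $\tau$. If it meets more than $d$ light wires, then following them to their terminals gives $\delta(x)\leq2\tau$. Otherwise it meets at least $2d$ segments. If one of these is met by the trees of more than $d$ terminals, then $\delta(x)\leq3\tau$. By double counting, at most $1/\tau$ terminals remain.

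(b) Order the parts cyclically, and use (LR) to send $d$ units from each part to the next. This shows that all but $O(\ell/(d\tau))$ parts $X$ are joined to another part by a path $P$ of length at most $\tau$. Start at the last vertex of $P$ on a light wire of $X$, or at the first vertex of $P$ if there is none. Follow $P$ until it ends, reaches a light wire, or has met $d$ segments. In the first two cases $\delta(X)\leq3\tau$. In the last case, $X$ is joined to each of $d$ segments by a path of length at most $2\tau$ meeting at most $d+1$ wires. If one of these segments arises for a second part, then $\delta(X)\leq5\tau$. At most $2/(d\tau)$ parts remain.
\end{proof}

Richness lets one path pass over many wires. The next lemma lets $\lambda$ paths do so, at the price of using $\lambda$ times fewer wires.

\begin{lem}\label{Tracks}
There is a constant $c$ with the following property. Let $\lambda\geq1$ and $2\leq n\leq N/(\lambda\ell^c)$ be integers. Every system of length at least $c\ell$ with $N$-rich clusters contains $n$ disjoint connected subgraphs, called \defn{tracks}, each containing a left port and a right port, such that the following holds. For every partition of the tracks into parts of size at most $\min\{\lambda,n/2\}$, there is a matching of at least $n/\ell^c$ pairs of tracks in different parts, whose pairs are joined by disjoint paths internally disjoint from all tracks.
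\end{lem}

\begin{proof}
Name the clusters $S_0,R_1,S_1,\dots,R_q,S_q$, where $q$ is a large multiple of $\ell$. Put
$$\rho:=\lambda\ell^3,\qquad \eta:=1/(100q),\qquad n_0:=\lfloor N/(4\rho)\rfloor.$$
In each $S_i$, take a spanning tree of the connected subgraph given by richness, and attach each wire to it by one edge. Since the tree is subcubic, it has $n_0$ disjoint subtrees, called \defn{rows}, each with at least $\rho$ wires attached. Keep exactly $\rho$ wires for each row. Join the kept wires through the clusters $R_i$ to form $N':=n_0\rho$ long wires.

For each $i$, the wires are the edges of a $\rho$-regular bipartite multigraph between the rows of $S_{i-1}$ and those of $S_i$. Split it into $\rho$ perfect matchings. In round $i$ we choose one of these, $F_i$, and call its wires \defn{fences}. Tracks will pass through $R_i$ along the fences. We also build a weighted graph $\Lambda$ on the wires, which records flows that avoid the fences.

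\emph{Round 1.} Apply Lemma~\ref{Short}(a) in $R_1$ with $d=2\lambda$. By averaging, choose $F_1$ so that the paths meeting its wires have weight at most $\eta N'/4$. Every other path adds its weight to the edge of $\Lambda$ between the two wires at whose terminals it ends. Apply Lemma~\ref{Decomp} with $\phi=\eta/(4\ell)$. A wire in a piece of size at most $\lambda$ has lost at least half of the unit it sent. So there are at most $\eta N'$ such wires, and they include $F_1$. Discard these pieces. The other pieces are the initial \defn{parts}.

\emph{Round $i\geq2$.} A wire is \defn{active} if it lies in a part and has not yet been a fence. Discard every part in which fewer than half of the wires are active. At most $\eta N'+2qn_0\leq2\eta N'$ wires are inactive. If one part remains, stop.

Otherwise, say $m$ parts remain. Apply Lemma~\ref{Short}(b) in $R_i$ to the active wires, with $d=\lceil\lambda/2\rceil$. By Markov's inequality, choose $F_i$ with at most $6\eta n_0$ inactive wires, so that the paths meeting its active wires have weight at most $18d^2m/\rho\leq dm/8$. Add the other paths to $\Lambda$. At least $3m/4$ parts still send at least $d/2$ units each. Now, while some set of two or more parts induces a $(d/4)$-edge-connected subgraph of $\Lambda$ once each part is contracted, merge them.

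Say $m'$ parts result. Repeatedly splitting along cuts of weight less than $d/4$ shows that the weight between them is less than $m'd/4$. If $m'>7m/8$, then fewer than $m/4$ old parts were merged. So $m/2$ unmerged parts send at least $d/2$ units each, a contradiction. Thus $m'\leq7m/8$, and the process stops within $q$ rounds, with a single part $W$.

\emph{Connectivity.} For every $U\subseteq W$, we claim that
\begin{equation}\label{cut}
\Lambda(U,W\setminus U)\geq\min\{|U|,|W\setminus U|,\lambda\}/\ell^{O(1)}.
\end{equation}
Move each piece in $W$ to the side containing its majority, and let $\mu$ be the number of wires moved. The cut has weight at least $\phi\mu$. If all pieces end on one side, then $\mu\geq\min\{|U|,|W\setminus U|\}$. Otherwise, $W$ is $(\lambda/8)$-edge-connected once its pieces are contracted, and $\Lambda$ has weighted degrees $O(\ell^3)$. So the cut has weight at least $\lambda/8-O(\ell^3\mu)$. In both cases \eqref{cut} follows.

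\emph{Tracks.} The chosen matchings link the rows into $n_0$ chains. Each chain gives a track, consisting of its rows and the portions of its fences between them. Extend it to a left port along its first fence, and to a right port along its last fence. Discard a track if one of its fences was inactive when chosen, or if its row in $S_0$ has no wire of $W$. Fewer than $n_0/2$ tracks are discarded. Keep any $n$ of the others.

Let $D$ be the union of the wires and the clusters $R_i$, minus the kept tracks. Let $x_u$ be the vertex at which the wire $u$ is attached to its row in $S_0$. Suppose that a flow path in $R_i$ contributed to the edge $uv$ of $\Lambda$. Then $u,v\notin F_1\cup\dots\cup F_i$, so the path extends along $u$ and $v$ to an $x_u$--$x_v$ walk in $D$. These walks have congestion $O(\ell^3)$.

For each kept track, choose a wire $u\in W$ of its first row, and represent the track by a leaf attached to $x_u$. Consider a partition as in the statement. By \eqref{cut}, separating the leaves of a part $X$ from the other leaves requires $|X|/\ell^{O(1)}$ edges. By (LC), there is a flow of value $n/\ell^{O(1)}$ between different parts. For some 2-colouring of the parts, at least half of this flow joins different colours. By integrality of maximum flow, there are $n/\ell^{O(1)}$ edge-disjoint paths between leaves of different colours. In a subcubic graph, such paths are vertex-disjoint.
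\end{proof}

\begin{proof}[Proof of Theorem~\ref{RichThm}]
Let $B=M^{O(1)}$ be chosen at the end, and put
$$s_j:=B^2(2M)^{j+1},\qquad n_1:=N/(B^2M^3).$$
Start with a set $X_1$ of $n_1$ wires given by the richness of the first cluster, and let $Z$ be the associated connected subgraph. We extend these wires to the right, and call them tracks.

In one \defn{round}, we link the current tracks through the next cluster to the tracks of Lemma~\ref{Tracks} in the following section. We may then name a partition, and receive a matching across it. Contracting each track at the end gives a minor of $S$ containing all the matchings. It suffices to find an $F$-model in this minor.

\emph{Blocks.} A \defn{block} of level $0$ is a single track, which is its own exit. Suppose the blocks of level $j-1$ are defined. Let $X_j$ be their set of exits, and assume $n_j:=|X_j|\leq n_1/M^{j-1}$. Then $j=O(\ell/\log M)$ and $n_js_j\leq2^{j+1}N/M$, so Lemma~\ref{Tracks} applies with $\lambda=s_j$. Run the process of Lemma~\ref{Game} on $X_j$, with $s:=\min\{s_j,n_j/2\}$. This takes $\ell^{O(1)}$ rounds. Afterwards, every partition of $X_j$ into parts of size at most $s$ is crossed by $n_j/\ell^{O(1)}$ edges.

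Contract the exits of each block of level $j-1$ to one vertex, whose size is their number. Apply Lemma~\ref{Decomp} with $\phi=\ell^{-O(1)}$ small enough. The pieces of size greater than $s$ have total size at least $n_j/\ell^{O(1)}$, since otherwise splitting them into singletons gives a partition crossed by too few edges. For each such piece $Y\subseteq X_j$, the blocks of level $j-1$ meeting $Y$ are the \defn{children} of a block of level $j$. This block is the union of its children, and has \defn{boundary} $Y$. If $s=n_j/2$, then there is one such block; call it the \defn{top} block, put $J:=j$, and stop. Otherwise choose $\lfloor|Y|/M\rfloor$ \defn{exits} in each boundary $Y$.

By induction, a block of level $j$ with boundary $Y$ has between $M^{j-1}|Y|$ and $(2M)^{j-1}|Y|$ tracks. Also $n_{j+1}\geq n_j/(M\ell^{O(1)})$. So the top block has at least $n_1/\ell^{O(J)}=n_1/M^{O(1)}$ tracks. In total, $\ell^{O(1)}$ clusters are used.

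\emph{Routing in a block.} Consider a block of level $j$ with boundary $Y$. We claim that for $y,y'\in Y$ there is a random $y$--$y'$ walk in the block, with at most $h_j=\ell^{O(j)}$ vertices, such that the following holds. If pairs are given weights totalling at most $\mu$ at each element of $Y$, then each track has expected weighted number of visits at most $h_j\mu$.

Consider this symmetric Markov chain on $Y$. With probability $\frac12$, stay. With probability $\frac14$, jump to a uniformly random exit of the current child. With probability $\frac14$, choose one of the matchings of level $j$ uniformly, and follow it if it leads to an element of $Y$. Given a cut of $Y$, move each child to its majority side, moving $a$ elements in all. The jumps carry $\Omega(a)$ across the cut. The matchings have at least $\phi(u-a)-a\ell^{O(1)}$ edges across it, where $u$ is the size of the smaller side. So the chain has conductance $\ell^{-O(1)}$. By Cheeger's inequality, after $T=\ell^{O(1)}$ steps every transition probability is at least $1/(2|Y|)$.

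Choose $z\in Y$ uniformly. From each of $y$ and $y'$, run the chain for $T$ steps, conditioned on ending at $z$. Each trajectory has at most twice its unconditioned probability, and the chain is doubly stochastic. So at each step, each element of $Y$ carries weight $O(\mu)$. Realise the jumps by the walks in the children. This proves the claim with $h_j=O(T)h_{j-1}$.

\emph{Embedding $F$.} Obtain $F'$ by subdividing each edge of $F$ twice. Insert each new vertex in the ordering beside its original neighbour. Divide each level-1 block within the top block into \defn{slots} of $B$ tracks, ignoring leftovers. Order the slots so that those of each block are consecutive. There are $N/M^{O(1)}$ slots, so for large $c$ we can assign the vertices of $F'$, in order, to the first slots.

For each vertex $v$, independently choose a uniformly random track $x_v$ in its slot. For each edge $uv$, use fresh randomness as follows. From $x_u$, walk to a uniformly random exit of its block of level $1$, then to one of its block of level $2$, and so on. Do the same from $x_v$. Join the two walks in the lowest block containing both slots.

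A block of level $j<J$ with $x$ exits has $x\geq s_j/(2M)$, and has at most $(2M)^jx$ tracks. It holds an interval of $F'$. So the expected number of edges that leave it through a given exit is
$$O\Big(\ell\sqrt{(2M)^jx}\,/x\Big)=O\Big(\ell\sqrt{(2M)^{j+1}/s_j}\Big)=O(\ell/B).$$
Each track is the start of at most $3/B$ walks in expectation. Hence each track is visited by $O(Jh_J\ell/B)$ walks in expectation, and each walk has at most $2Jh_J$ vertices.

For edges $e,f$ of $F'$ with no common end, consider the event that their walks meet. These two walks are independent. So for fixed $e$, the probabilities of these events sum to $O(J^2h_J^2\ell/B)$. Each event shares random variables only with events involving one of $O(1)$ edges. For a suitable $B=M^{O(1)}$, the Lov\'asz Local Lemma shows that all the events can be avoided.

The branch set of $v\in V(F)$ is the union of the walks for the edges of $F'$ at $v$. These sets are disjoint, and the walks for the middle edges join them as required.
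\end{proof}

\section{Poor Systems}\label{Poor}

\begin{thm}\label{PoorThm}
Let $S$ be a system of width $w\geq M^3$ and length at least $\ell^2$, and let $N:=w/M^2$.
\begin{enumerate}
\item[(a)] If $S$ is not $N$-rich, then $T_M(\Gamma)$ is a minor of $S$ for some ribbon graph $\Gamma$ with $\tw(\Gamma)\geq w/(M\ell^2)$.
\item[(b)] If $S$ is a ribbon graph whose double is not $N$-rich, then such a $\Gamma$ can be chosen so that $T_M(\Gamma)$ is drawn in $S$ with load $O(1)$.
\end{enumerate}
\end{thm}

Richness lifts to the double, so throughout this section $S$ is not $N$-rich.

\subsection*{Flat strips}

In the \defn{contact graph} of a linkage, two wires are adjacent if they are joined by a path internally disjoint from all wires. If the host graph is connected, then so is the contact graph. A spanning tree of the contact graph with $N$ leaves certifies richness: use the other wires, together with the paths representing the tree edges. Bankevich and Karpov~\cite{BK11} proved that a connected graph with $s$ vertices of degree other than $2$ has a spanning tree with at least $s/4$ leaves. Hence:
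\begin{equation}\label{few}
\text{if the host is not $N$-rich, then at most $4N$ wires have degree other than $2$.}
\end{equation}

A linkage in $S$ is \defn{direct} if each wire meets each cluster in a single subpath. A cluster is \defn{inner} if it is neither first nor last. A \defn{strip} of width $b$ is a sequence of wires $P_0,\dots,P_{b+1}$ in which each \defn{inner} wire $P_i$, $1\leq i\leq b$, has neighbours $P_{i-1}$ and $P_{i+1}$ only. Its \defn{zone} in a cluster $C$ consists of the portions of these wires in $C$, and all bridges of the linkage in $C$ that are attached to an inner wire. So the zone is attached to the rest of $C$ only along $P_0$ and $P_{b+1}$.

Let $a_i$ and $a_i'$ be the left and right ends of $P_i$ in $C$. A \defn{cross} consists of an $a_l$--$a'_{l'}$ path $p$ in the zone, and a disjoint path $p'$ in the zone from
$$\{a_i:i<l\}\cup\{a_i':i<l'\}\qquad\text{to}\qquad\{a_i:i>l\}\cup\{a_i':i>l'\}.$$
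The strip is \defn{flat} if it has no cross in any inner cluster. Substrips of flat strips are flat.

\begin{lem}\label{Strips}
For every $b$, a direct linkage with $u$ wires contains at least $u/(b+5)-O(N)$ disjoint flat strips of width $b$.
\end{lem}

\begin{proof}
Delete the vertices of degree other than $2$ from the contact graph (or one vertex, if it is a cycle). This leaves $O(N)$ paths. Indeed, by \eqref{few}, at most $4N$ of these paths suffice to connect the deleted vertices, and each other path can supply a leaf of a spanning tree.

The contact graph within the first cluster is a connected spanning subgraph, so it misses at most one edge of each path. The same holds for the last cluster. Delete these edges, and cut the resulting paths into sequences $P_{-2},P_{-1},P_0,\dots,P_{b+2}$. There are at least $u/(b+5)-O(N)$ such sequences.

Whenever $P_0,\dots,P_{b+1}$ has a cross $p,p'$, replace these wires by the single wire obtained by extending $p$ along $P_l$ and $P_{l'}$. In the new linkage, $P_{-1}$ is adjacent to $P_{-2}$, and to the new wire via the first cluster. It is also adjacent to $P_{b+2}$: extend $p'$ along dropped wires to the end clusters, and there step between consecutive dropped wires. Distinct strips have disjoint zones, so all replacements can be made at once. By \eqref{few}, at most $4N$ of the strips have a cross.
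\end{proof}

Fix the zone of a flat strip in an inner cluster. Let $L_1,\dots,L_p$ be disjoint paths in it, called \defn{lanes}, each from some $a_i$ to some $a'_j$ and avoiding $L_0:=P_0$ and $L_{p+1}:=P_{b+1}$. Number them in the order of their left ends. A \defn{rung} is a path in the zone joining two of $L_0,\dots,L_{p+1}$ and internally disjoint from all of them. Then:
\begin{itemize}
\item[(F1)] the right ends of the lanes come in the same order as the left ends;
\item[(F2)] every rung joins consecutive paths $L_i$ and $L_{i+1}$;
\item[(F3)] two disjoint rungs between $L_i$ and $L_{i+1}$ have their ends in the same order on both.
\end{itemize}
A failure of (F1) or (F2) is a cross. A failure of (F3) gives a cross by exchanging the tails of $L_i$ and $L_{i+1}$ along the two rungs.

Let $\mathcal Q$ be a set of disjoint paths in the zone, each with both ends on $P_0\cup P_{b+1}$ and internally disjoint from $P_0\cup P_{b+1}$. Call such a path a \defn{transversal} if it joins $P_0$ to $P_{b+1}$, and a \defn{U-turn} otherwise. A \defn{chord} of a lane is a subpath of a path in $\mathcal Q$ with both ends on that lane, no edge on a lane, and no other vertex on a lane. Rerouting a lane along a chord removes an edge from the union of the lanes and $\mathcal Q$. So all chords can be eliminated without changing the ends of the lanes. Then, by (F2) and (F3), the paths $L_0,\dots,L_{p+1}$ and the members of $\mathcal Q$ that meet a lane form a plane graph. In it, the $L_i$ are horizontal lines, and each rung runs between consecutive lines.

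Lanes and transversals form a \defn{wall} if each transversal meets the lanes in order, each in one subpath, and each lane meets the transversals in the order in which they leave $P_0$.

\begin{lem}\label{Wall}
If $\mathcal Q$ consists of transversals, then the lanes and $\mathcal Q$ can be rerouted within their union, keeping the ends of every path, so that they form a wall.
\end{lem}

\begin{proof}
Minimise the number of edges in the union. Then no lane has a chord, so the union is plane as above. Likewise, no transversal can be shortcut along a lane. Suppose that some transversal visits $L_{i-1},L_i,L_{i-1}$ consecutively, with $i$ minimum. Then $i\geq2$. Since there is no shortcut, the part of $L_{i-1}$ between the two visits contains a further visit by a transversal. By planarity, that visit has no rung to $L_i$. So it is preceded and followed by visits to $L_{i-2}$, contradicting the choice of $i$. Thus each transversal visits the lanes in order, and planarity gives the rest.
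\end{proof}

\begin{lem}\label{Clear}
Consider the zone of a flat strip of width $3h$, and a set $\mathcal Q$ as above. There are $h$ lanes with the same ends as $P_{h+1},\dots,P_{2h}$, and a rerouting of $\mathcal Q$ in the zone that keeps all ends, with the following properties. The transversals form a wall with these lanes. The U-turns avoid this wall. No vertex is on more than three U-turns.
\end{lem}

\begin{proof}
Start with $P_1,\dots,P_{3h}$ as lanes, eliminate chords, and take the plane drawing. Leave unchanged the U-turns that meet no lane. Let $R$ be any other U-turn with ends on $P_0$. Let $\Delta(R)$ be the disc bounded by $R$ and $P_0$. The \defn{height} of $R$ is the largest $i$ such that $R$ meets $L_i$. If $R'$ lies inside $\Delta(R)$, then $R'$ has smaller height than $R$.

Let $j(R)$ be one third of the height of $R$, rounded up. Take the part of the interior of $\Delta(R)$ that lies below $L_{j(R)}$, and its component adjoining $P_0$. Replace $R$ by the boundary of this component, without the portion on $P_0$. The new path lies in $R\cup L_{j(R)}$ and in $\Delta(R)$, and does not rise above $L_h$. If $R'$ is inside $\Delta(R)$ and $j(R')<j(R)$, then the new $R'$ lies strictly inside the new $R$. So U-turns whose new paths share a vertex are nested and have the same value of $j$, and there are at most three of them.

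Treat the U-turns at $P_{3h+1}$ symmetrically. Now no U-turn meets a transversal or any of $L_{h+1},\dots,L_{2h}$. Apply Lemma~\ref{Wall} to these lanes and the transversals.
\end{proof}

\subsection*{Ribbons}

Put $m:=M+5$ and $m':=10^5m$. Fix a direct linkage $\mathcal P$ with $w$ wires. By Lemma~\ref{Strips}, it has $n=\Theta(w/M)$ disjoint flat strips, called \defn{groups}, of the following form. The inner wires of a group consist of four substrips of width $9m$, separated by three \defn{gaps} of $m'$ wires each.

A \defn{ribbon} is an ordered family of disjoint paths, again called lanes. Two ribbons \defn{cross cleanly} if their intersection consists of \defn{crossings}, as follows. In a crossing, each lane of either ribbon meets all lanes of the other, consecutively and in order (or all in reverse order), each in one subpath. All lanes of a ribbon visit its crossings in the same order.

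\begin{lem}\label{Round}
Let $C$ be an inner cluster. Let $\mathcal A$ and $\mathcal B$ be disjoint sets of $x\geq n/200$ gaps each, with no two of these gaps in one group. Then $C$ contains:
\begin{itemize}
\item $4n$ disjoint \defn{long ribbons}, one for each substrip, whose $m$ lanes have the same ends in $C$ as the middle $m$ wires of that substrip; and
\item at least $x/15$ disjoint \defn{short ribbons}, whose $m-2$ lanes run from left ports of gaps to right ports of gaps.
\end{itemize}
Long and short ribbons cross cleanly. The short ribbons are assigned distinct gaps in $\mathcal A$ and distinct gaps in $\mathcal B$. For each gap assigned to a short ribbon, and any two long ribbons of that group on opposite sides of the gap, the short ribbon crosses at least one of the two.
\end{lem}

\begin{proof}
Link the $xm'$ left ports of $\mathcal A$ to the $xm'$ right ports of $\mathcal B$ in $C$. In the zone of each substrip, apply Lemma~\ref{Clear} with $h=3m$ to the subpaths of this linkage. Each vertex is now on at most three of the resulting walks. By Menger's Theorem, their union contains a linkage $\mathcal R$ with at least $xm'/3$ wires. Each transversal is either contained in a wire of $\mathcal R$ or internally disjoint from $\mathcal R$.

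Thus each substrip has a wall with $3m$ lanes. Its \defn{columns} are the portions, between the first and last lane, of the transversals used by $\mathcal R$. The wall meets $\mathcal R$ only in these columns. Call its middle $m$ lanes the \defn{core}.

Extend $\mathcal R$ along $\mathcal P$ to a direct linkage of $S$, and apply Lemma~\ref{Strips} with $b=m$. Discard the at most $8n$ strips in which an inner wire contains the first or last column of a wall. Let $Q_0,\dots,Q_{m+1}$ be a remaining strip, restricted to $C$.

A \defn{run} is a maximal sequence of consecutive columns of one wall lying on inner wires of this strip, together with the lanes between the two neighbouring columns. These two columns, the \defn{flanks}, lie on $Q_0\cup Q_{m+1}$, since consecutive columns lie on equal or adjacent wires. Each run lies in the zone of the strip. No two runs share a flank, since otherwise two lanes, each followed in both directions from that flank, give rungs violating (F3). A run is \defn{full} if it has one flank on $Q_0$ and one on $Q_{m+1}$. Otherwise it is \defn{partial}.

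\emph{Avoiding partial runs.} Start with $L_i:=Q_i$ for $1\leq i\leq m$, and treat partial runs one at a time. We maintain that the $L_i$ meet each untreated run only in whole columns, and avoid the core of each treated run.

Suppose that an untreated partial run $R$ is met by $L_i$ for some $2\leq i\leq m-1$. By symmetry, its flanks lie on $Q_0$. By (F2), $L_1$ also meets $R$. The first and last vertices in $R$ of any $L_j$ lie on the top or bottom lane of $R$. We claim that all these vertices, for all $j$, lie on the same lane.

Suppose that $L_1$ first enters $R$ at the top and last leaves at the bottom, or the reverse. Let $p$ follow $L_1$ to its first column, go along that column to a core lane, along that lane to its last column, and then follow $L_1$ again. Let $p'$ follow $L_i$ to its first vertex in $R$. Since $p$ meets each of the top and bottom lanes in one column only, $p'$ can continue along its lane, away from $p$, to a flank, and then along $Q_0$ to its left end. This is a cross.

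So $L_1$ first enters and last leaves at, say, the top. Suppose that some other $L_j$ first enters or last leaves at the bottom. Let $p$ be $L_1$ shortcut along the top lane. Let $p'$ consist of the relevant end portion of $L_j$, the bottom lane, and $Q_0$. This is again a cross, which proves the claim.

Now use the top $m$ lanes of $R$ and its columns to link the first entry vertices to the last exit vertices. This is possible by Menger's Theorem, since these vertices lie on distinct columns, and at most $m$ paths are needed. Joining the new paths to the initial and final portions of the $L_j$ treats $R$. By (F1), each $L_j$ keeps its ends.

\emph{Forming the ribbons.} Eventually $L_2,\dots,L_{m-1}$ meet cores only in full runs. The core lanes of the full runs, taken between their flanks, are transversals of the strip. Those of one run leave $Q_0$ consecutively and in order. Apply Lemma~\ref{Wall} to these transversals and $L_2,\dots,L_{m-1}$. The new lanes form a short ribbon, and each full run becomes a crossing. Distinct strips have disjoint zones, so we can do this for all strips at once. The resulting cores are the long ribbons.

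Consider $L_i$, where $2\leq i\leq m-1$, just before the last rerouting. It starts in a gap of $\mathcal A$ and ends in another group, so it reaches one of the two outer wires of its starting group. Take two walls of this group on opposite sides of the gap, and one core lane from each. If $L_i$ avoided both lanes, then it would give a cross in the group. So the strip has a full run in one of these two walls. The same holds for the gap in which $L_i$ ends.

At least $(1-o(1))xm'/3-8nm\geq xm'/6$ wires have an index in $\{2,\dots,m-1\}$ in a remaining strip. Choose a maximal set of them with distinct strips, distinct starting gaps and distinct final gaps. Each chosen wire excludes at most $m+2m'$ wires, so at least $x/15$ are chosen. Keep the short ribbons of their strips.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{PoorThm}]
We apply Lemma~\ref{Round} in successive inner clusters. The long ribbons concatenate, following $\mathcal P$ in the unused clusters.

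In the first application, let $\mathcal A$ and $\mathcal B$ each consist of half of the middle gaps. A short ribbon assigned to a middle gap crosses both long ribbons on one side of it. Call these three ribbons a \defn{hub}, and associate the hub with the gap between its two long ribbons. Using only the gaps in $\mathcal A$, we obtain $n'\geq n/40$ hubs with no ribbon in common.

Given a partition of the hubs into parts of size at most $n'/2$, split the parts into two classes of at least $n'/4$ hubs each. Apply Lemma~\ref{Round} to $n'/4$ associated gaps from each class. The short ribbons give a matching of at least $n'/60$ pairs of hubs across the partition. By Lemma~\ref{Game}, after $O(\ell)$ rounds we have a graph $E$ on the hubs, of maximum degree $O(\ell)$, in which every such partition is crossed by $\Omega(n')$ edges.

Trim each ribbon to $M+3$ consecutive lanes, numbered $0,\dots,M+2$. Below, $\Gamma_1$ is the multigraph whose vertices are the crossings, and whose edges are the stretches of ribbon between consecutive crossings. It has maximum degree at most $4$.

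\emph{Case (a).} Keep lanes $1,\dots,M$, and contract the subpaths shared by two lanes. Each crossing becomes an $M\times M$ grid. Orient these grids so that as many edges of $\Gamma_1$ as possible are untwisted, and let $\Gamma$ consist of the untwisted edges. Then $T_M(\Gamma)$ is a minor of $S$. Reversing the grids in a vertex-set changes the status of exactly the edges leaving it. So $\Gamma$ contains at least half of every edge-cut of $\Gamma_1$.

\emph{Case (b).} Consider lane $i$ of a ribbon, where $1\leq i\leq M$. The ribbons crossing it supply rungs to lanes $i-1$ and $i+1$. Call the lane \defn{consistent} if, in the surface of $S$, all rungs to lane $i+1$ leave it on one side, and all rungs to lane $i-1$ leave it on the other. Otherwise, one rung of each kind leaves it on the same side.

Take all long ribbons, or all short ribbons of one round, and extend their lanes along $\mathcal P$ to a linkage. Lift this linkage to the double, using for each inconsistent lane $i$ the copy opposite those two rungs. The unused copy makes lanes $i-1$ and $i+1$ adjacent. So lane $i+1$ has at least three neighbours. By \eqref{few} applied to the double, there are $O(N\ell)$ inconsistent lanes in all. Delete their ribbons before defining $\Gamma_1$, and keep lanes $1,\dots,M$ of the others.

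In each remaining crossing, lane $i$ of one ribbon and lane $j$ of the other cross in the surface. By consistency, the sign of this crossing does not change with $j$ for fixed $i$, nor with $i$ for fixed $j$. So the whole crossing has the cyclic orders of a plane grid. Consistency also shows that no stretch of ribbon is twisted. Shrinking the shared subpaths, we obtain $T_M(\Gamma)$ drawn in $S$ with load $O(1)$, where $\Gamma:=\Gamma_1$.

\emph{Treewidth.} Each hub with no deleted ribbon is a connected subgraph of $\Gamma_1$; place a mark on one of its vertices. There is a set $X$ of at most $\tw(\Gamma)+1$ vertices such that each component of $\Gamma-X$ has at most $n'/2$ marks. At most $4|X|$ edges of $\Gamma$ leave these components, and hence at most $8|X|$ edges of $\Gamma_1$ do. So some set $X'$ of at most $9|X|$ vertices has the same property in $\Gamma_1$.

Partition the hubs by the component of $\Gamma_1-X'$ containing them. Hubs that meet $X'$ or have a deleted ribbon become singletons. Each vertex of $\Gamma_1$ lies on two ribbons, so this partition is crossed by $O(|X|\ell+N\ell^2)$ edges of $E$. Since $N\ell^2=o(n')$, we get $|X|=\Omega(n'/\ell)=\Omega(w/(M\ell))$.
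\end{proof}

\section{Almost-Linear Upper Bound}\label{Main}

We need three more lemmas. The first prepares the planar graph. Let $A$ be an apex graph with $t$ vertices, where $A-z$ is planar. Add edges to make $A-z$ connected, and replace each vertex by a cycle. This gives a connected subcubic plane graph $H_0$ with $O(t)$ vertices. Call these cycles \defn{vertex-cycles}. If a graph contains a model of $H_0$, and a disjoint connected subgraph with a neighbour in the image of each vertex-cycle, then it has an $A$-minor.

\begin{lem}\label{Cut}
\emph{(a)} Every subcubic planar multigraph has a vertex-ordering in which $O(\sqrt m)$ edges leave each interval of $m$ vertices.

\emph{(b)} For each $b\geq1$, there is a connected plane multigraph $H'$ with $O(t/b+1)$ vertices, all of degree $1$ or $3$, such that $H_0$ can be drawn in $H'$ with load $O(b)$, and each vertex-cycle runs along the band of a pendant edge. If $b\geq|V(H_0)|$, then $H'$ is a single edge.
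\end{lem}

\begin{proof}
(a) This is the argument of \cite{BL84}. Add isolated vertices so that the order is a power of $2$. Consider a set of $x$ vertices with $e$ edges leaving it. Repeated use of the planar separator theorem~\cite{LT79} orders the set so that $O(\sqrt x)$ of its internal edges leave each prefix. Some cyclic interval of $x/2$ vertices is incident with $e/2\pm3$ of the leaving edges. So the set splits into halves, each left by at most $e/2+O(\sqrt x)$ edges. Split recursively, starting from the whole graph. Every resulting set of size $x$ is left by $O(\sqrt x)$ edges. In the resulting ordering, each interval is a disjoint union of such sets, at most two of each size.

(b) Split a spanning tree of $H_0$ into $p=O(t/b+1)$ subtrees with at most $b$ vertices each, taking $p=1$ if possible. Shrink each subtree to a point of the sphere. The other edges become non-crossing arcs, $O(b)$ at each point. Call a loop \defn{trivial} if it bounds a disc containing none of the other points. By Euler's formula, the non-trivial arcs fall into $O(p)$ homotopy classes relative to the points.

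Draw one arc for each class. Replace each point by a plane tree that joins the arcs ending there to one new leaf, so that all degrees are $1$ or $3$. This is $H'$; if $p=1$, take a single edge. Put each subtree in the square of its leaf. Lead all other edges at that subtree out along the pendant band, and through the tree to their arcs. Trivial loops turn back in the next square. Each vertex-cycle has an edge outside the subtrees, so it runs along a pendant band.
\end{proof}

The next lemma is the only use of the radius.

\begin{lem}\label{Roots}
Let $G$ have radius at most $r$ and contain $T_\theta(\Gamma)$ as a minor, where $\theta\geq r\ell$. Let $\Pi$ be a set of $w$ pendant edges of $\Gamma$. Then there are $\theta'=\Omega(\theta/r)$ and a set $Y$ of at most $w/100$ vertices of $\Gamma$ such that the following graph is a minor of $G$. Take $T_{\theta'}(\Gamma-Y)$, subdivide every edge in the remaining bands of $\Pi$, and add a vertex adjacent to all subdivision vertices.
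\end{lem}

\begin{proof}
Subdivide each edge of $\Pi$ by a \defn{root} vertex, whose two edges use the left and right sides of its square. By Lemma~\ref{Draw}, the new graph with thickness $\theta_1=\Omega(\theta)$ is a minor of $G$. Contractions do not increase the radius, so we may assume that it is a subgraph of $G$.

Let $\theta':=\lfloor\varepsilon\theta_1/r\rfloor$ for a small constant $\varepsilon$. In each root patch, mark $2\theta'$ evenly spaced vertices on the diagonal of the middle third. Let $Z$ be the union of shortest paths from the marked vertices to a centre of $G$. Then $Z$ is connected and $|V(Z)|\leq4\varepsilon\theta_1w$. So at most $w/100$ patches contain more than $\theta_1/100$ vertices of $Z$. Put their vertices in $Y$, using the adjacent leaf in place of a root.

Call a row or column of a patch \defn{clean} if it avoids $Z$. In each remaining patch, choose $\theta'$ clean rows and $\theta'$ clean columns in the middle third. In each band, choose $\theta'$ edges in the middle third whose lines are clean at both ends. The clean lines in the outer thirds of the patches link the chosen edges to the chosen lines, in order. This gives a model of $T_{\theta'}(\Gamma-Y)$ avoiding $Z$, where in root patches we use only the chosen rows.

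It remains to choose these rows well. In a root patch, at most $\theta_1/100$ rows are not clean. So for at least half of the marked vertices, a clean row of the middle third follows before the next marked vertex. Choose the first such row for $\theta'$ of them. Extend $Z$ from each of these marked vertices, along its column, until just before that row. The added vertices lie on no clean line, and $Z$ now has a neighbour on each chosen row.
\end{proof}

\begin{lem}\label{Prune}
Let $S$ be a system of width $w\geq1000$, and let $Y$ be a set of at most $w/100$ vertices. Then $S-Y$ contains a system of the same length and of width $\lfloor w/20\rfloor$, whose ports are ports of the corresponding clusters of $S$.
\end{lem}

\begin{proof}
Put $y:=w/100$, and fix a cluster $C$. Consider a separation of $C-Y$ of order $x<w/4$. Since left ports can be linked to right ports, one side contains at most $x+y$ ports of each kind. Call it the \defn{small} side. The other side contains more than $w/2$ ports of each kind.

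Let $X$ be a set of at most $w/10$ ports of one kind, outside $Y$. Its \defn{excess} is the maximum, over these separations, of the number of elements of $X$ on the small side minus the order. The excess is at most $y$. Suppose it is positive. Then every maximiser has order less than $w/10$, so the union and intersection of the small sides of two maximisers are again small sides. By submodularity, both are maximisers. Hence some element of $X$ is on the small side of every maximiser, and deleting it lowers the excess. So deleting at most $y$ elements makes the excess non-positive.

By Menger's Theorem, if a set of left ports and a set of right ports both have non-positive excess, then any equal-sized subsets of them are linked in $C-Y$. Between consecutive clusters, choose $\lfloor w/10\rfloor$ edges avoiding $Y$. Delete at most $2y$ of them so that both sets of ends have non-positive excess, and keep $\lfloor w/20\rfloor$ of the rest. Treat the two ends of the system in the same way. Replace each cluster by the component of $C-Y$ containing its chosen ports.
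\end{proof}

\begin{proof}[Proof of Theorem~\ref{Apex}]
Choose a large constant $c_2$, and then a larger constant $c_1$. It suffices to show that if $k\geq rtM^{c_1}$, then every graph $G$ of radius at most $r$ and treewidth at least $k$ has an $A$-minor.

We maintain a ribbon graph $\Gamma$ and numbers $\theta$ and $\kappa\leq k$, such that $T_\theta(\Gamma)$ is a minor of $G$ and $\tw(\Gamma)\geq\kappa$. By Theorem~\ref{CC}, we can start with $\theta=1$ and $\kappa=k/\ell^{O(1)}$.

While $\kappa\geq M^{c_2}$, do the following. Let $c$ be the constant in Theorem~\ref{RichThm}. By Theorem~\ref{CC}, $\Gamma$ contains a system of length $\ell^{c+2}$ and width $\kappa/\ell^{O(1)}$, whose left ports have degree $1$. If $\theta\geq r\ell$, then apply Lemma~\ref{Roots} to this system, with $\Pi$ the edges at its left ports, and remove the resulting set $Y$ by Lemma~\ref{Prune}. Call the resulting system $S$. Let $w$ be its width, and put $N:=w/M^2$. Split $S$ into $\ell^c$ sections of length $\ell^2$. Let $S^*$ be the system whose clusters are these sections if $\theta=1$, and their doubles otherwise.

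If every cluster of $S^*$ is $N$-rich, stop. Otherwise apply Theorem~\ref{PoorThm} to a section that fails, using (a) if $\theta=1$ and (b) otherwise. By Lemma~\ref{Draw}, this gives a new triple in which $\theta$ is multiplied by $\Omega(M)$, and $\kappa$ is divided by $M\ell^{O(1)}$.

There are $O(\ell/\log M)$ steps, so throughout the process
\begin{equation}\label{product}
\theta\kappa\geq k/M^{O(1)}.
\end{equation}
The process ends in one of three ways.

\emph{Case 1: all clusters of $S^*$ are $N$-rich, and $\theta<r\ell$.} By \eqref{product}, $N/M^c\geq|V(H_0)|$. By Lemma~\ref{Cut}(a), $H_0$ is balanced. So Theorem~\ref{RichThm} gives an $A$-minor in $S^*$. Since $S^*$ is a minor of $T_\theta(\Gamma)$, we are done.

\emph{Case 2: all clusters of $S^*$ are $N$-rich, and $\theta\geq r\ell$.} Let $\theta'$ be as in Lemma~\ref{Roots}. Apply Lemma~\ref{Cut}(b) with $b$ a small constant multiple of $\theta'$. Obtain $F$ from $H'$ by replacing each vertex of degree $3$ by a copy of $K_{2,3}$, with its three edges attached to the three vertices of degree $2$. By Lemma~\ref{Cut}(a), $F$ is balanced. By \eqref{product},
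$$|V(F)|=O(rt/\theta+1)\leq N/M^c.$$
Since $F$ is subcubic, Theorem~\ref{RichThm} gives a subdivision of $F$ in $S^*$ whose leaves are left ports.

Consider one copy of $K_{2,3}$, with sides $\{x,y\}$ and $\{v_1,v_2,v_3\}$. Keep either the paths $v_1xv_3$ and $v_2yv_3$, or the paths $v_1yv_3$ and $v_2xv_3$. The two choices give opposite cyclic orders at $v_3$, so one of them agrees with $H'$. Thus $H'$ is drawn in $S$ with load $O(1)$, and each of its pendant edges runs along a band of $\Pi$.

Hence $H_0$ is drawn in $S$ with load $O(b)$, and each vertex-cycle runs along a band of $\Pi$. By Lemma~\ref{Draw}, $T_{\theta'}(S)$ contains a subdivision of $H_0$ with the same property. By Lemma~\ref{Roots}, $G$ has an $A$-minor.

\emph{Case 3: $\kappa<M^{c_2}$.} We still have $\kappa\geq1$, so $\Gamma$ has an edge. By \eqref{product}, $\theta\geq rt\ell$. Apply Lemma~\ref{Roots} to the graph consisting of this edge. Then $Y=\emptyset$ and $\theta'=\Omega(t\ell)$. By Lemma~\ref{Cut}(b), $H_0$ can be drawn in a single edge with load $O(t)$, with each vertex-cycle running along the band. We conclude as in Case 2.
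\end{proof}

\begin{proof}[Proof of Theorem~\ref{Planar}]
Add a dominant vertex to $H$, giving an apex graph $A$. Deleting any vertex of $A$ leaves a graph containing $H$. So adding a dominant vertex to an $H$-minor-free graph gives an $A$-minor-free graph of radius at most $1$. Hence $g(H)\leq g(A,1)$.
\end{proof}

\section{Lower Bounds}\label{Lower}

Thickened expanders show that Theorem~\ref{Apex} is tight up to the factor $\psi(rt)^{O(1)}$.

\begin{prop}
For $r\geq1$ and $t\geq3$, we have $g(K_{3,t},r)\in\Omega(rt)$.
\end{prop}

\begin{proof}
For bounded $r$ take $K_{t+2}$, and for bounded $t$ take a square grid of radius $\Theta(r)$. Otherwise, let $\Gamma$ be a cubic expander on $n$ vertices, where $n$ is a small constant multiple of $t$, and let $\theta:=\lfloor r/2\rfloor$. Obtain $G$ from $T_\theta(\Gamma)$ by adding a vertex with one neighbour in each patch. Then $G$ has radius at most $r$ and Euler genus $O(n)$. Since $K_{3,t}$ has Euler genus at least $(t-2)/2$, it is not a minor of $G$.

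Delete any $\varepsilon n\theta$ vertices from $T_\theta(\Gamma)$. All but $3\varepsilon n$ patches keep more than two thirds of their rows and of their columns intact. The intact lines of two such patches that are adjacent lie in one component. For small $\varepsilon$, expansion shows that one component contains more than half of all the vertices. So $\tw(G)\in\Omega(n\theta)$.
\end{proof}

\section{Tree-treewidth}

The \defn{tree-treewidth} of $G$ is the least $s$ such that $G$ has a tree-decomposition in which every bag induces a graph of treewidth at most $s$. Hendrey and Wood~\cite{HW25} showed that it is at most $g(A,2)$ for $A$-minor-free graphs, and deduced the bound $O^\ast(t^{18})$. Theorem~\ref{Apex} gives the following, whose exponent is optimal because of $K_{t-1}$.

\begin{cor}
If $A$ is an apex graph with $t$ vertices, then every $A$-minor-free graph has tree-treewidth at most $t^{1+o(1)}$.
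\end{cor}

\section{Open Problems}

The factor $\psi^{O(1)}$ arises because the hierarchy in Section~\ref{Rich} and the iteration in Section~\ref{Main} each lose a poly-logarithmic factor at every level. Is $g(H)\in O(t\log t)$ for every planar graph $H$ with $t$ vertices? This would extend the conjecture of Robertson, Seymour and Thomas~\cite{RST94} from grids to all planar graphs.

For fixed $A$, Theorem~\ref{Apex} is slightly superlinear in $r$. Is $g(A,r)\in O(rt+t\log t)$? Finally, our results do not settle the conjecture of Hendrey and Wood~\cite{HW25} that treewidth $O^\ast(pq)$ forces disjoint connected subgraphs of treewidth at least $p$ whose contraction has treewidth at least $q$.

\end{document}
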